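\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}

\title[Rainbow cycles in digraphs and directed cages]{A non-uniform rainbow version of the Caccetta-H\"aggkvist conjecture, and the structure of directed cages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\begin{abstract}
Seymour and Sullivan proposed a strengthening of the Caccetta-H\"aggkvist conjecture that is both rainbow and non-uniform: if a family of digraphs on a common vertex set has no rainbow directed cycle, then some vertex reaches, by rainbow paths, at least as many vertices as the sum of its out-degrees. We prove this up to a factor $1-o(1)$, provided that each single out-degree is small compared with the sums. We also determine the extremal digraphs for the Caccetta-H\"aggkvist problem with large girth, when in-degrees are bounded from below as well. For large $g$, a digraph with all in- and out-degrees at least $r$, directed girth larger than $g$ and at most $gr+1$ vertices is obtained from circulants by iterated substitution. This gives the complete list of directed cages of large girth, in every degree.
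\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

For a digraph $D$ (without loops or parallel arcs) let $dgirth(D)$ be the length of a shortest directed cycle, and let $\delta^+(D)$ and $\delta^-(D)$ be the minimum out-degree and in-degree. Caccetta and H\"aggkvist \cite{CH} conjectured that every $n$-vertex digraph satisfies
\[dgirth(D)\le \Big\lceil \frac{n}{\delta^+(D)}\Big\rceil .\]
As in \cite{ABCGZ}, we refer to this as the CHC. Improving on Chv\'atal and Szemer\'edi \cite{CS}, Shen proved it up to an additive error of $73$. We use his result in the following form.

\begin{theorem}\cite{Shen02}\label{thm:shen}
A digraph with minimum out-degree at least $d$ and no directed cycle of length at most $t$ has at least $(t-73)d+1$ vertices.
\end{theorem}

Aharoni, Berger, Chudnovsky, Guo and Zerbib \cite{ABCGZ} studied two ways of strengthening the CHC: taking all the out-degrees into account, and asking for rainbow cycles. Their rainbow version is the undirected one of \cite{ADH}; see \cite{HH,HLLX} for later progress on it. An older conjecture strengthens the CHC in both ways at once.

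\begin{definition}
Let $\cG=(G_1,\ldots,G_N)$ be digraphs on a common vertex set. The arcs of $G_i$ are said to have \emph{color} $i$. A directed path or cycle is \emph{rainbow} if its arcs are taken from distinct $G_i$. The \emph{total degree} of $v$ is $\deg(v)=\sum_i\deg^+_{G_i}(v)$. We call $\cG$ \emph{$(k,\Delta)$-bounded} if every vertex has outgoing arcs in at most $k$ colors, and at most $\Delta$ of them in each color.
\end{definition}

\begin{conjecture}[Seymour and Sullivan, {\cite[Section 6.1]{Sullivan}}]\label{con:SS}
If $\cG$ has no rainbow cycle, then some vertex $v$ reaches at least $\deg(v)$ other vertices by rainbow paths.
\end{conjecture}

In particular, as conjectured by Seymour, total degrees at least $n$ on $n$ vertices should force a rainbow cycle. For identical digraphs $G_i$ this is the CHC. The cases of Conjecture \ref{con:SS} recorded in \cite{Sullivan} are Cayley digraphs of a common group, and families in which all colors but one have out-degrees at most $1$. We are not aware of an earlier bound for general families. We prove:

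\begin{theorem}\label{thm:rainbow}
There is an absolute constant $C$ such that, in a $(k,\Delta)$-bounded family with all total degrees at least $d$ and no rainbow cycle, every vertex reaches at least
\[d-C\big(d^2\Delta\log_2^2(2k)\big)^{1/3}\]
other vertices by rainbow paths.
\end{theorem}

Applied to a vertex of minimum total degree $d$, this gives Conjecture \ref{con:SS} up to a factor $1-o(1)$ whenever $\Delta\log_2^2(2k)=o(d)$. Deleting arcs we can always arrange that $k\le d$, so $\Delta=o(d/\log^2d)$ suffices. Also, as $k\to\infty$, any $k$ digraphs on $n$ vertices with minimum out-degrees at least $(1+o(1))n/k$ have a rainbow cycle. With no assumption on $\Delta$ we get:

\begin{theorem}\label{thm:log}
A $(k,\Delta)$-bounded family on $n$ vertices with no rainbow cycle has a vertex of total degree at most $12n(\lfloor\log_2k\rfloor+1)$.
\end{theorem}

Both theorems are proved in Section \ref{sec:rainbow}.

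Sections \ref{sec:circle} and \ref{sec:cages} concern the extremal digraphs. A \emph{directed cage} is a smallest $r$-regular digraph of a given directed girth. Behzad, Chartrand and Wall \cite{BCW} conjectured that for girth $g+1$ its order is $gr+1$. This is attained by the circulant on $\Z_{gr+1}$ with generators $1,\ldots,r$. Their conjecture is known for $r\le5$ \cite{HR}, for $g$ large in terms of $r$ \cite{Shen00}, and for vertex-transitive digraphs \cite{Ham}. The case $g=3$ follows from the recently announced proof of the second neighborhood conjecture \cite{OpenAI}; see \cite{GJK}.

One difficulty is that the circulant is far from being the only example. The following class is Bondy's construction \cite{Bondy}, with different digraphs allowed in different blocks, as in Razborov's list of conjectured extremal configurations for $g=3$ \cite{Razborov}.

\begin{definition}
Let $\cC_g$ be the smallest class of digraphs that contains the one-vertex digraph and is closed under the following operation. Take $h\ge1$ and disjoint members $D_0,\ldots,D_{gh}$ of the same order, and add all arcs from $D_i$ to $D_{i+1},\ldots,D_{i+h}$, with indices modulo $gh+1$.
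\end{definition}

By induction, a member of $\cC_g$ of order $n$ is strongly connected, is regular of degree $(n-1)/g$, and has no directed cycle of length at most $g$. We show that for large girth there are no other extremal digraphs.

\begin{theorem}\label{thm:cages}
There exists $g_0$ such that the following holds for all $g\ge g_0$ and all $r\geq 1$. If $\delta^+(D),\delta^-(D)\ge r$, $dgirth(D)>g$ and $|V(D)|\le gr+1$, then $|V(D)|=gr+1$ and $D\in\cC_g$.
\end{theorem}

Thus the directed cages of degree $r$ and girth $g+1$ are exactly the members of $\cC_g$ of order $gr+1$. For example, the circulant is the only cage when $gr+1$ is prime. For the sake of the induction we prove a stronger statement, from which Theorem \ref{thm:cages} is immediate.

\begin{theorem}\label{thm:exact}
Let $g$ be sufficiently large and let $K=\lceil g^{9/10}\rceil$. Every $n$-vertex digraph $D$ with $dgirth(D)>g$ satisfies
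\[n-1\ge (g-K)\,\delta^+(D)+K\,\delta^-(D),\]
with equality if and only if $D\in\cC_g$.
\end{theorem}

\begin{remark}
We do not compute $g_0$, and we do not prove the exact CHC without an in-degree condition. That condition cannot be relaxed much without settling the CHC for the same $g$. Indeed, substituting a counterexample for every vertex of the circulant on $\Z_{gh+1}$ gives counterexamples with $\delta^-/\delta^+\to1$ as $h\to\infty$.
\end{remark}

Two ideas are borrowed. Deleting a set and redirecting the arcs that enter it goes back to \cite{CS}. Studying a set of minimum boundary, and applying induction inside it, is in the spirit of Hamidoune's connectivity method \cite{Ham}.

\section{Rainbow paths and cycles in families of digraphs}\label{sec:rainbow}

In this section $L=\lfloor\log_2k\rfloor+1$, and an arc is counted once for each of its colors. Note that a closed walk of positive length whose arcs have distinct colors contains a rainbow cycle. We start with a non-uniform bound for a single digraph.

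\begin{lemma}\label{lem:sum}
Every $n$-vertex digraph without sinks has a directed cycle on which the sum of the out-degrees is at most $6n$.
\end{lemma}

\begin{proof}
Use induction on $n$, the case $n=2$ being clear. Suppose that there is a non-empty set $X$ with $|X|\le 2n/3$ in which every vertex has at least two thirds of its out-neighbors. Induction in $X$ then gives a cycle with sum at most $\frac32\cdot6|X|\le6n$.

Otherwise start from $X=\{v\}$. As long as $|X|\le2n/3$, choose $u\in X$ with more than a third of its out-neighbors outside $X$, and add them to $X$. The out-degrees of the chosen vertices sum to less than $3n$. So $v$ reaches more than $2n/3-1\ge(n-1)/2$ other vertices by paths on which the out-degrees, except the last, sum to less than $3n$. As this holds for every $v$, two vertices reach each other in this way. The resulting closed walk contains the required cycle.
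\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:log}]
Suppose that all total degrees exceed $12nL$. An arc has at most $k$ colors. So for every $v$ there is a power of two $m(v)$ such that more than $6n/m(v)$ arcs leaving $v$ have at least $m(v)$ colors each. Applied to these arcs, Lemma \ref{lem:sum} gives a cycle on which $\sum1/m(v)<1$. List its arcs in increasing order of $m(v)$. The $i$th arc has more than $i$ colors, so distinct colors can be chosen greedily.
\end{proof}

The main step is a bound on the number of vertices.

\begin{theorem}\label{thm:order}
There is an absolute constant $C_0$ such that a $(k,\Delta)$-bounded family on $n$ vertices, with all total degrees at least the integer $d\ge1$ and with no rainbow cycle, satisfies $n\ge d-C_0(d^2\Delta L^2)^{1/3}$.
\end{theorem}

\begin{proof}
Fix $k$ and $\Delta$, and use induction on $n$. The constants implied by $O(\cdot)$ below do not depend on $C_0$, which is chosen large. Deleting arcs, we may assume that all total degrees equal $d$. In particular $d\le k\Delta$ and $d\le N\Delta$. Put $q=(\Delta L^2/d)^{1/3}$. We have to show that $n\ge(1-C_0q)d$, so we may assume that $q<1/C_0$ and $n<d$.

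Let $t=\lceil qN/L\rceil$ and $m=td/N$. Then $qd/L\le m\le qd/L+\Delta$, and hence
\begin{equation}\label{eq:scales}
\Delta L\le q^2m,\qquad Lm\le 2qd .
\end{equation}
Choose colors $c_1,\ldots,c_t$ independently and uniformly at random, and let $J$ be the set of chosen colors. Let $B_s$ be the set of vertices $u$ with $\sum_{i\le s}\deg^+_{G_{c_i}}(u)>(1+3q)m$, and put $B=B_t$. For $s=t$ this sum has mean $m$, and its terms lie in $[0,\Delta]$. By Chernoff's inequality, a given vertex is in $B$ with probability at most $e^{-3q^2m/\Delta}\le e^{-3L}\le k^{-4}$. So $\E|B|\le\Delta/k^3$.

For a vertex $v$ let $X_0(v)=\{v\}$. If $c_s$ has not been chosen before, obtain $X_s(v)$ from $X_{s-1}(v)$ by adding all its out-neighbors in color $c_s$. Otherwise let $X_s(v)=X_{s-1}(v)$. Every vertex of $X_t(v)$ is reached from $v$ by a rainbow path with colors in $J$.

\begin{claim}
$\E|X_t(v)|\ge(1-O(q))m$ for every $v$.
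\end{claim}

\begin{proof}
We may assume that $\E|X_t(v)|\le m$. Condition on $c_1,\ldots,c_{s-1}$, write $X=X_{s-1}(v)$, and suppose that $v\notin B_{s-1}$. By Theorem \ref{thm:log}, some $u\in X\setminus B_{s-1}$ sends at most $12L|X|$ arcs into $X\setminus B_{s-1}$. It sends at most $k|B_{s-1}|$ arcs into $B_{s-1}$, and at most $2m$ of its arcs have a color that was already chosen. So the expected number of vertices added in step $s$ is at least
\[\big(d-2m-12L|X|-k|B_{s-1}|\big)/N .\]
The event $v\in B_{s-1}$ has probability at most $k^{-4}$, and $dk^{-4}\le\Delta$. Removing the conditioning and using \eqref{eq:scales}, the expected increment is at least
\[(d-2m-12Lm-2\Delta)/N=(1-O(q))d/N.\]
Now sum over $s$.
\end{proof}

Fix an outcome for which $\frac1n\sum_v|X_t(v)|-(k+1)|B|\ge(1-O(q))m$. By double counting there is a vertex $w\notin B$ such that the set $I=\{v: w\in X_t(v)\}$ satisfies
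\[|I|\ge(1-O(q))m+k|B| .\]
No arc with color outside $J$ goes from $w$ to $I$, since it would close a rainbow cycle.

Form a new family as follows. Delete the colors in $J$ and the vertices in $I\cup B$, and add $\Delta$ copies of $w$, each with the remaining outgoing arcs of $w$. Arcs into $B\setminus I$ are lost. Every arc into $I$ is redirected to a copy of $w$, with arcs of the same color and tail going to different copies. The new family is $(k,\Delta)$-bounded, and its total degrees are at least
\[d'=\lceil d-(1+3q)m-k|B|\rceil\le d-m .\]

The new family has no rainbow cycle. Such a cycle would have to visit a copy of $w$. Its segment from one copy to the next corresponds to a walk from $w$ to $I$ in the original family, with distinct colors outside $J$. Continuing to $w$ with colors in $J$ would give a rainbow cycle there.

The new family has at most $n-|I|+\Delta<n$ vertices. By induction (or trivially, if $d'\le0$),
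\[n-|I|+\Delta\ge d'-C_0\big((d-m)^2\Delta L^2\big)^{1/3}\ge d'-C_0qd+\tfrac23C_0qm .\]
Therefore $n\ge d-C_0qd+\big(\frac23C_0-O(1)\big)qm\ge(1-C_0q)d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rainbow}]
We may assume that $d$ is an integer and that $\Delta\le d$. Let $R$ be the set of vertices other than $v$ that are reached from $v$ by rainbow paths. Call a color \emph{essential} for $u\in R$ if every rainbow path from $v$ to $u$ uses it, however the distinct colors are assigned. The arcs leaving $u$ in inessential colors end in $R$, and so do the arcs leaving $v$.

Take $R$ together with $\Delta$ copies of $v$, and redirect the arcs leaving each $u\in R$ in its essential colors to copies of $v$, as above. All degrees are preserved. A rainbow cycle in this family would have to visit a copy of $v$. It would then contain a rainbow path from a copy of $v$ through $R$ to some $u$, followed by an arc whose color is essential for $u$. This is impossible. So Theorem \ref{thm:order} gives $|R|+\Delta\ge d-C_0(d^2\Delta L^2)^{1/3}$, and we may take $C=C_0+1$.
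\end{proof}

\section{Placing a tight digraph on a circle}\label{sec:circle}

From now on $g$ is large, and
\[K=\lceil g^{9/10}\rceil,\qquad \lambda=\lceil g^{3/5}\rceil,\qquad j=10\lambda .\]
Asymptotic notation refers to $g\to\infty$, uniformly over all digraphs. For a vertex or set $S$, let $B_t^+(S)$ be the set of vertices reached from $S$ by directed paths of length at most $t$. Let $B_t^-(S)$ be the set of vertices that reach $S$ by such paths. Both contain $S$.

\begin{lemma}\label{lem:balls}
Let $F$ be a locally finite digraph with no directed cycle of length at most $g$.
\begin{enumerate}[(a)]
\item If $\delta^+(F)\ge d\geq 0$ and $0\le t\le g$, then $|B_t^+(v)|\ge(t-74)d+1$ for every $v$.
\item Every finite non-empty set $U$ contains a vertex $u$ with $|B_j^+(u)\cap U|\le1+O(\lambda|U|/g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Assume that $t>74$. In $B_t^+(v)$, replace the out-neighborhood of each vertex at distance exactly $t$ from $v$ by that of $v$. A cycle that uses a new arc has length at least $t$. Apply Theorem \ref{thm:shen}.

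(b) Join $u\in U$ to the other vertices of $B_j^+(u)\cap U$. This digraph has no directed cycle of length at most $\lfloor g/j\rfloor$. Apply Theorem \ref{thm:shen} again.
\end{proof}

Call an $n$-vertex digraph $D$ \emph{tight} if $dgirth(D)>g$, $\delta^+(D)=r\ge1$, $\delta^-(D)=r-x$ with $x\ge0$, and
\[\sigma:=gr-Kx+1-n\ge0 .\]
We show that a tight digraph winds around a circle of length $g$. It is convenient to state this for the digraph obtained by unrolling the circle.

\begin{lemma}\label{lem:cover}
Let $D$ be tight. There are an infinite digraph $\widetilde D$, an automorphism $\tau$ of it, and a \emph{position} function $p:V(\widetilde D)\to\Z$ with $p(\tau v)=p(v)+g$, such that $D=\widetilde D/\tau$, the projection preserves in- and out-degrees, and the following hold in $\widetilde D$.
\begin{enumerate}
\item[(P1)] If $uv$ is an arc, then $|p(v)-p(u)|\le\lambda$.
\item[(P2)] If $\lambda\le p(v)-p(u)\le g-5\lambda$, then $\dist(u,v)\le p(v)-p(u)+\lambda$.
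\item[(P3)] If $\dist(u,v)\le g-4\lambda$, then $-\lambda<p(v)-p(u)<\dist(u,v)+\lambda$.
\item[(P4)] No walk of length between $1$ and $g$ leads from $v$ to $\tau^av$, for any $a\in\Z$.
\item[(P5)] Every vertex reaches a vertex of larger position, and is reached from a vertex of smaller position.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\gamma=g^{1/10}$. By Theorem \ref{thm:shen} we have $n>(g-73)r$, so $Kx\le73r$. By Lemma \ref{lem:balls}(a), $|B_t^\pm(u)|\ge(t-O(\gamma))r$ for $0\le t\le g$. The sets $B_t^+(u)$ and $B_{g-t}^-(u)$ share only $u$, and $n\le gr+1$. Hence
\[|B_t^\pm(u)|/n=t/g+O(\gamma/g)\qquad(0\le t\le g).\]
Let $\rho(u,v)=\min\{\dist(u,v),g\}$ and $f=\rho-g/2$. For fixed $u$ and uniformly random $v$, it follows that both $f(u,v)$ and $f(v,u)$ have mean $O(\gamma)$ and second moment $g^2/12+O(g\gamma)$. Since $f(u,v)+f(v,u)\ge0$ for $v\ne u$, we also get
\begin{equation}\label{eq:anti}
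\E_v|f(u,v)+f(v,u)|=O(\gamma).
\end{equation}

Fix $u$, choose $v,w$ independently and uniformly, and let $Z=f(u,v)+f(v,w)+f(w,u)$. Except with probability $O(1/g)$ the three vertices are distinct. In that case $Z\ge-g/2$, and the same holds for the reversed triangle. With \eqref{eq:anti} this gives $\E(|Z|-g/2)_+=O(\gamma)$, and so $\E(Z^2-g^2/4)_+=O(g\gamma)$. On the other hand, each cross term in $\E Z^2$ is $O(g\gamma)$, as is seen by averaging first over one of $v,w$. So $\E Z^2=g^2/4+O(g\gamma)$. It follows that $\E|Z^2-g^2/4|=O(g\gamma)$, and therefore
\[\E\big||Z|-g/2\big|=O(\gamma).\]

For random variables $a,b$ write $a\approx b$ if the expected distance from $a-b$ to $g\Z$ is $O(\gamma)$. By the last display and \eqref{eq:anti}, for every fixed $u$,
\begin{equation}\label{eq:cocycle}
\rho(u,v)+\rho(v,w)\approx\rho(u,w).
\end{equation}
Fix a vertex $o$. Subtracting \eqref{eq:cocycle} for $u$ from \eqref{eq:cocycle} for $o$ gives $\rho(o,w)-\rho(u,w)\approx\rho(o,v)-\rho(u,v)$. Fixing a suitable $v$, we find $p(u)\in\Z_g$ such that
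\[\rho(u,w)\approx\rho(o,w)-p(u)\qquad\text{for random }w.\]
By \eqref{eq:anti}, for any two fixed vertices $u,v$ and random $w$,
\begin{equation}\label{eq:via}
\rho(u,w)+\rho(w,v)\approx p(v)-p(u).
\end{equation}
We draw three conclusions about $D$.

(i) \emph{If $uv$ is an arc, then $p(u)$ and $p(v)$ are within $\lambda$ of each other in $\Z_g$.} Indeed, $\rho(u,w)\le\rho(v,w)+1$ for all $w$, and both sides have mean $g/2+O(\gamma)$. So $\rho(u,w)\approx\rho(v,w)$.

(ii) \emph{If $p(v)-p(u)\equiv t$ with $\lambda\le t\le g-\lambda$, then $\dist(u,v)\le t+\lambda$.} The error in \eqref{eq:via} exceeds $\lambda/4$ for a fraction $O(\gamma/\lambda)=o(\lambda/g)$ of the vertices $w$. So it is at most $\lambda/4$ for some $w$ with $\rho(u,w)\le\lambda/2$. For this $w$ the left side of \eqref{eq:via} lies in $[0,g+\lambda/2]$. Hence it is at most $t+\lambda/4<g$, and both its terms are true distances.

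(iii) \emph{For every $u$ there is $v$ with $p(v)-p(u)\equiv t$ and $g/5\le t\le4g/5$.} Averaging \eqref{eq:via} over $v$ and using \eqref{eq:cocycle} gives $\rho(u,v)\approx p(v)-p(u)$ for random $v$. About half of the vertices $v$ satisfy $g/4\le\rho(u,v)\le3g/4$.

The vertices of $\widetilde D$ are the pairs $(v,a)$ with $a\in\Z$ and $a\equiv p(v)$, the position of $(v,a)$ being $a$. Join $(u,a)$ to $(v,b)$ if $uv$ is an arc and $|b-a|\le\lambda$. Let $\tau(v,a)=(v,a+g)$. By (i) the degrees are preserved, and (P1) and (P4) are clear.

For (P3), follow a shortest path from $u$ to $v$, and suppose that the inequalities first fail at a vertex $y$, after $i$ steps. If $p(y)\le p(u)-\lambda$, then $p(u)-p(y)<2\lambda$. By (ii) we can return from $y$ to $u$ in $D$ within $3\lambda$ steps. If $p(y)-p(u)\ge i+\lambda$, then $p(y)-p(u)<g-2\lambda$. By (ii) we can return within $g-i$ steps. Both cases contradict $dgirth(D)>g$.

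For (P2), lift the path given by (ii). By (P3) the lift ends at $v$, and not at another translate of $v$. Finally, (P5) follows from (iii) and (P2).
\end{proof}

\section{The extremal digraphs}\label{sec:cages}

We prove Theorem \ref{thm:exact} by induction on $n$, with $g$ fixed. Members of $\cC_g$ give equality, and the case $\delta^+=\delta^-=0$ is trivial. If $\delta^->\delta^+$, the inequality for the reversed digraph gives strict inequality for $D$. So it suffices to take a tight digraph $D$, assume the theorem for smaller digraphs, and show that $D\in\cC_g$.

We work in $\widetilde D$. The plan is to follow a growing ball around the circle indefinitely. After $g$ steps its front falls short of a full turn, and the missing set will be a block to which the induction applies.

Let $\kappa^+$ be the minimum of $|B_1^+(S)\setminus S|$ over non-empty sets $S$ whose positions are bounded above. Let $\kappa^-$ be the minimum of $|B_1^-(S)\setminus S|$ over non-empty sets whose positions are bounded below. Considering single vertices and (P5), we see that $1\le\kappa^+\le r$ and $1\le\kappa^-\le r-x$. Put
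\[\kappa=\min\{\kappa^+,\kappa^-\},\qquad\eps=r-\kappa,\qquad M=g\eps+1 .\]
The blocks will have about $M$ vertices. We use three error terms,
\[\theta=Mg^{-2/5},\qquad\xi=Mg^{-3/10},\qquad H=Mg^{-1/5}.\]
Note that $\lambda\eps=O(\theta)$. For a finite non-empty set $S$,
\begin{equation}\label{eq:grow}
|B_t^\pm(S)|\ge|S|+t\kappa .
\end{equation}

A \emph{cut} is a set $X$ with $\{p\le a\}\subseteq X\subseteq\{p\le b\}$ for some $a,b$. We measure it by $\mu(X)=|X\cap\{p>0\}|-|\{p\le0\}\setminus X|$. Thus $\mu(\tau X)=\mu(X)+n$. An arc \emph{enters} $X$ if its head is in $X$ and its tail is not. For a vertex $v$ and $t\ge j$ define the cuts
\[X_t(v)=B_t^+(v)\cup\{p\le p(v)+\lambda\},\qquad Y(v)=\{p<p(v)-\lambda\}\setminus B_j^-(v).\]
By (P2) and (P3),
\begin{equation}\label{eq:window}
\{p\le p(v)+9\lambda\}\subseteq X_j(v)\subseteq\{p<p(v)+11\lambda\}.
\end{equation}
In particular $X_{t+1}(v)=B_1^+(X_t(v))$.

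We call the sequence $X_t=X_t(v)$, $t\ge j$, the \emph{thread} of $v$. Its \emph{gains} are
\[\eta_t=\mu(X_{t+1})-\mu(X_t)-\kappa\ge\kappa^+-\kappa\ge0,\]
and we write $G[a,b)=\sum_{a\le t<b}\eta_t$. Every vertex of $X_t$ has at least $\eps-\eta_t$ out-neighbors in $X_t$. Every vertex outside $X_{t+1}$ has at least $\eps-x-\eta_t$ in-neighbors outside $X_{t+1}$.

Let $\Gamma(v)=\mu(X_j(v))-\mu(Y(v))-2j\kappa$. By (P3) and (P4) we have $X_{g-j}(v)\subseteq\tau Y(v)$. Therefore the thread of $v$ satisfies
\begin{equation}\label{eq:close}
\Gamma(v)+G[j,g-j)\le n-g\kappa=M-Kx-\sigma .
\end{equation}

The next lemma says that a set of large minimum out-degree forces $\Gamma$ to be large.

\begin{lemma}\label{lem:plateau}
Let $S$ be a non-empty set with positions bounded above, in which every vertex has at least $e$ out-neighbors, where $0\le e\le\eps$. Then some $z\in S$ satisfies $\Gamma(z)\ge ge+1-O(\theta)$. If $S$ is a cut, the same $z$ also satisfies $\mu(X_j(z))\ge\mu(S)+j\kappa-O(\theta)$.
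\end{lemma}

\begin{proof}
Choose $z\in S$ with $\mu(X_j(z))$ maximal, and subject to this with $p(z)$ maximal. By \eqref{eq:window}, $S\subseteq\{p<p(z)+2\lambda\}$. Let $U_t=B_t^+(z)\cap S$ and $U=U_{g-2j}$. For $u\in U$ we have $p(u)>p(z)-\lambda$, so $X_j(u)$ contains $\{p\le p(z)+8\lambda\}$, and in particular $S$. By (P3) and (P4), the sets
\[Y(z),\qquad B_j^-(z)\setminus\{z\},\qquad U\cup B_j^+(u)\]
are disjoint subsets of $X_j(u)$. The choice of $z$ and \eqref{eq:grow} now give
\[\Gamma(z)\ge\mu(X_j(u))-\mu(Y(z))-2j\kappa\ge|U|+1-|U\cap B_j^+(u)| .\]
Choosing $u$ by Lemma \ref{lem:balls}(b), we get $\Gamma(z)\ge(1-O(\lambda/g))|U|$. So $|U|\le2M$ by \eqref{eq:close}. By Lemma \ref{lem:balls}(a) applied inside $S$, $|U|\ge(g-2j-74)e+1$. This proves the first assertion.

Since $|U|\le2M$, some $t\le g-3j$ satisfies $|U_{t+j}\setminus U_t|=O(\theta)$. By Lemma \ref{lem:balls}(b) there is $u\in U_t$ with $|B_j^+(u)\cap U_t|\le1+O(\theta)$. As $B_j^+(u)\cap S\subseteq U_{t+j}$, we get $|B_j^+(u)\setminus S|\ge j\kappa-O(\theta)$. The second assertion follows, since $X_j(u)\supseteq S\cup B_j^+(u)$.
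\end{proof}

Reversing the arcs and negating the positions interchanges $X_j(v)$ with the complement of $Y(v)$, and preserves $\Gamma(v)$. So the first assertion also holds for sets with positions bounded below, with in-neighbors in place of out-neighbors.

\begin{claim}\label{cl:start}
We have $\sigma=O(\theta)$ and $gx=O(\xi)$, and some vertex $z_0$ has a thread with $G[j,g-j)=O(\xi)$.
\end{claim}

\begin{proof}
Apply Lemma \ref{lem:plateau} to a set attaining $\kappa^+$, with $e=r-\kappa^+$. All gains are at least $\eps-e$, so \eqref{eq:close} yields
\[ge+1-O(\theta)+(g-2j)(\eps-e)\le M-Kx-\sigma .\]
Thus $Kx+\sigma=O(\theta)$, and $gx=O(\xi)$. If $\kappa=\kappa^+$, the vertex just found has $\Gamma\ge M-O(\theta)$. Otherwise apply the reversed lemma to a set attaining $\kappa^-$, with $e=\eps-x$, to get a vertex with $\Gamma\ge M-O(\xi)$. In both cases \eqref{eq:close} completes the proof.
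\end{proof}

We next need two facts about arbitrary threads. The first is that a thread leaves no holes far behind its front.

\begin{lemma}\label{lem:fill}
If $(X_s)$ is a thread and $u\in X_s$, then $X_{s+j}$ contains $\{p\le p(u)+8\lambda\}$, and hence also $X_j(u)$.
\end{lemma}

\begin{proof}
Let the thread be that of $v$, and let $p(y)\le p(u)+8\lambda$. By \eqref{eq:window} we may assume that $p(y)>p(v)+9\lambda$. Then $p(u)>p(v)+\lambda$, so there is a path of length at most $s$ from $v$ to $u$. Its first vertex $u'$ with $p(u')\ge p(y)-9\lambda$ has $p(u')<p(y)-8\lambda$. By (P2), $\dist(u',y)\le j$.
\end{proof}

The second turns a single misplaced vertex or arc into a loss of order $M$. It is the source of the exact structure.

\begin{lemma}\label{lem:two}
Let $(X_s)$ and $(X'_t)$ be threads, with gains $\eta_s$ and $\eta'_t$. Suppose that $u\in X_s$ and $y\notin X'_t$, where $t\ge2j$, and that either $y=u$ or $yu$ is an arc. Then
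\[\mu(X_{s+j})-\mu(X'_{t-j})-2j\kappa\ge1+\frac g3\max\{0,\ \eps-\eta_s,\ \eps-x-\eta'_{t-1}\}.\]
\end{lemma}

\begin{proof}
Let $b=\lfloor g/2\rfloor-j-1$. Let $U^+$ be the out-ball of radius $b$ around $u$ in the digraph induced on $X_s$. Let $U^-$ be the in-ball of radius $b$ around $y$ in the digraph induced on the complement of $X'_t$. By Lemma \ref{lem:balls}(a), $|U^+|+|U^-|-1$ is at least the right side of the desired inequality.

Put $A^+=B_j^+(U^+)$ and $A^-=B_j^-(U^-)$. By (P4) these sets share at most one vertex. By (P3), $A^+\subseteq\{p>p(y)-\lambda\}$ and $A^-\subseteq\{p<p(u)+\lambda\}$. By Lemma \ref{lem:fill}, $X'_{t-j}\subseteq\{p<p(y)-8\lambda\}$, and $X_{s+j}$ contains $A^+$, $A^-$ and $X'_{t-j}$. The cut $X'_{t-j}$ misses $A^+$ because of the positions. It misses $A^-$ because $B_j^+(X'_{t-j})=X'_t$ misses $U^-$. Hence
\[\mu(X_{s+j})-\mu(X'_{t-j})\ge|A^+|+|A^-|-1,\]
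and \eqref{eq:grow} completes the proof.
\end{proof}

From now on $X_s$, $\eta_s$ and $G$ refer to the thread of the vertex $z_0$ from Claim \ref{cl:start}. Put $T=\lfloor g/10\rfloor$. We show that small gains persist for more than a full turn.

\begin{claim}\label{cl:extend}
If $a\ge j$ and $G[a,a+T)\le H$, then $G[a,a+g+2j)\le600H$.
\end{claim}

\begin{proof}
It is enough to prove that if $A=G[a,a+T)\le M/100$, then
\[G[a,a+g-j)\le22A+O(\theta),\]
since we can apply this at $a$ and then at $a+\lfloor g/2\rfloor$.

By averaging, some $s\in[a,a+T-3j)$ satisfies $g(\eta_s+\eta_{s+2j})\le21A$. In particular $\eta_s\le\eps$. Apply Lemma \ref{lem:plateau} to $S=X_s$ with $e=\eps-\eta_s$, and let $(X'_t)$ be the thread of the resulting vertex. Then $\mu(X'_j)\ge\mu(X_s)+j\kappa-O(\theta)$. By \eqref{eq:close}, the gains of $(X'_t)$ over $[j,g-j)$ sum to at most $g\eta_s+O(\theta)$. By Lemma \ref{lem:fill}, $X'_t\subseteq X_{s+t}$ for all $t\ge j$.

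If there were a vertex in $X_{s+2j}\setminus X'_{2j}$, Lemma \ref{lem:two} would give
\[\frac M4\le\frac{M-g\eta_{s+2j}}3\le\mu(X_{s+3j})-\mu(X'_j)-2j\kappa\le A+O(\theta),\]
which is false. So $X_{s+t}=X'_t$ for all $t\ge2j$, and $G[s+2j,s+g-j)\le21A+O(\theta)$. Since $G[a,s+2j)\le A$, we are done.
\end{proof}

We can now apply the induction hypothesis. Let $X_s^-=\tau^{-1}X_{s+g}$ and $W_s=X_s\setminus X_s^-$.

\begin{claim}\label{cl:key}
If $s\ge2j$ and $G[s-j,s+g+j)\le600H$, then
\begin{equation}\label{eq:key}
G[s,s+g)+\sigma\le(g-K)\eta_s+K\eta_{s+g-1}.
\end{equation}
If equality holds, then $X_s^-\subseteq X_s$, no arc enters $X_s$, and $W_s$ induces a member of $\cC_g$ of degree $\eps-\eta_s=\eps-x-\eta_{s+g-1}$.
\end{claim}

\begin{proof}
If $\eta_s$ or $\eta_{s+g-1}$ exceeds $\eps/2$, then, being a positive integer, it is at least $M/(3g)$. The right side of \eqref{eq:key} is then at least $Mg^{-1/10}/3$, while the left side is $O(H)$. So the inequality is strict in this case. Assume that both gains are at most $\eps/2$, and let
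\[m=\mu(X_s)-\mu(X_s^-)=n-g\kappa-G[s,s+g)=M-Kx-\sigma-G[s,s+g).\]
Thus $m=(1-o(1))M$, and $m<n$.

The sequence $(\tau^{-1}X_t)$ is a thread with the same gains as $(X_t)$. For a vertex in $X_s^-\setminus X_s$, Lemma \ref{lem:two} would give
\[1\le G[s-j,s)+G[s+g,s+g+j)-m<0.\]
So $X_s^-\subseteq X_s$, and $|W_s|=m$.

Next apply Lemma \ref{lem:two} with both threads equal. An arc entering $X_s$ would give $G[s-j,s+j)\ge M/6$. An arc entering $X_{s+g}$ would give $G[s+g-j,s+g+j)\ge M/6-gx/3$. Both are impossible, so no arc enters $X_s$ or $X_s^-$.

Consequently the out-neighbors of a vertex of $W_s$ lie in $W_s\cup(X_{s+1}\setminus X_s)$, and its in-neighbors lie in $W_s\cup\tau^{-1}(X_{s+g}\setminus X_{s+g-1})$. So the digraph induced on $W_s$ has minimum out-degree at least $\eps-\eta_s$ and minimum in-degree at least $\eps-x-\eta_{s+g-1}$. By (P4) and the induction hypothesis,
\[m-1\ge(g-K)(\eps-\eta_s)+K(\eps-x-\eta_{s+g-1}),\]
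which is \eqref{eq:key}. Equality forces both degree bounds to be attained, and $W_s$ to induce a member of $\cC_g$. Members of $\cC_g$ are regular, so the two bounds coincide.
\end{proof}

\begin{claim}\label{cl:forever}
We have $\sigma=0$, and for all sufficiently large $s$ the hypothesis of Claim \ref{cl:key} is satisfied and equality holds in \eqref{eq:key}.
\end{claim}

\begin{proof}
Let $Q_s=\sum_{i=0}^{g-2}(g-K-1-i)\,\eta_{s+i}$. Then
\[Q_{s+1}-Q_s=G[s,s+g)-(g-K)\eta_s-K\eta_{s+g-1},\]
so \eqref{eq:key} says that $Q_{s+1}\le Q_s-\sigma$.

We show by induction on $s\ge j$ that $G[s,s+T)\le H$. For $s\le2j$ this follows from Claim \ref{cl:start}. Let $s>2j$. By the induction hypothesis and Claim \ref{cl:extend}, Claim \ref{cl:key} applies at every index in $[2j,s)$. Since $K\ge3j$,
\[Q_s\le Q_{2j}\le g\,G[j,g-j)=O(g\xi).\]
Claim \ref{cl:extend} at $s-1$ gives $G[s,s+g)\le600H$, and so
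\[Q_s\ge\frac g2\,G[s,s+T)-600KH .\]
Hence $G[s,s+T)\le O(\xi)+1200KH/g\le H$, completing the induction.

It follows that Claim \ref{cl:key} applies at every $s\ge2j$, and that the integers $Q_s$ are non-increasing and bounded below. So they are eventually constant, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
By Claims \ref{cl:key} and \ref{cl:forever}, $\eta_s=\eta_{s+g-1}+x$ for all large $s$. Gains are non-negative, so $x=0$, and $\eta_s$ is eventually periodic with period $g-1$. Equality in \eqref{eq:key} now reads $G[s+1,s+g)=(g-1)\eta_s$, and by periodicity the left side does not depend on $s$. Thus $\eta_s$ is eventually equal to a constant $\eta$, and $g\eta\le600H$. Put $\ell=\kappa+\eta$ and $m=n-g\ell$, so that $|W_s|=m$ for large $s$.

Fix a large $s_0$, and let $\cX$ be the family of cuts $\tau^aX_s$ with $a\in\Z$ and $s\ge s_0$. No arc enters a member of $\cX$. If $Z,Z'\in\cX$ and $Z\not\subseteq Z'$, then Lemma \ref{lem:two} gives
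\[\mu(Z)-\mu(Z')\ge\frac{M-g\eta}3-2j\eta>0 .\]
So $\cX$ is a chain, and its members are determined by their values of $\mu$.

These values form a full residue class modulo $\gcd(\ell,n)=\gcd(\ell,m)$. If this modulus were smaller than $m$, some member of $\cX$ would lie strictly between $X_s^-$ and $X_s$. No arc enters it, contradicting the strong connectivity of $W_s$. Therefore $\ell=hm$ for some integer $h\ge1$, and $n=(gh+1)m$.

Let $V_i$, $i\in\Z$, be the differences between consecutive members of $\cX$, in increasing order. They partition $V(\widetilde D)$, and $\tau V_i=V_{i+gh+1}$. Each $V_i$ is a translate of some $W_s$, so it induces a member of $\cC_g$ of order $m$ and degree $\eps-\eta=r-\ell$. No arc enters a member of $\cX$, and $B_1^+$ raises $\mu$ by $hm$ on $\cX$. Hence all arcs leaving $V_i$ end in $V_{i+1}\cup\cdots\cup V_{i+h}$. This union has exactly $\ell$ vertices, and every out-degree is at least $r$, so all these arcs are present. Passing to the quotient by $\tau$, we conclude that $D\in\cC_g$.
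\end{proof}

\end{document}
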